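\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cl}{\mathrm{cl}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{An elementary proof of sharp semiclassical spectral asymptotics for Schr\"odinger operators with non-smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Mikkelsen's sharp asymptotics for the counting function ($d\geq3$) and the Riesz means of order $\gamma\in(0,1]$ ($d\geq4$) of a semiclassical Schr\"odinger operator in $L^2(\R^d)$. A commutator sum rule shows that the local Riesz means almost solve a first order differential equation in the energy, and we integrate this equation. No pseudo-differential calculus, propagator or Tauberian theorem is used. The proof also needs less regularity: near the classically allowed region the potential has to be Lipschitz for the counting function, and of class $C^{1,1}$ for the Riesz means.
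\end{abstract}

\section{Introduction}

Let $H=-\hbar^2\Delta+V$ be a semiclassical Schr\"odinger operator in $L^2(\R^d)$. Put $g_0=\boldsymbol{1}_{(-\infty,0]}$ and $g_\gamma(t)=t_-^\gamma$ for $\gamma>0$, where $t_-=\max(0,-t)$. Weyl's law is the statement that
\begin{equation}\label{EQ:weyl}
	\Tr\big[g_\gamma(H)\big]=\frac{1}{(2\pi\hbar)^d}\int_{\R^{2d}}g_\gamma(p^2+V(x))\,dxdp+o(\hbar^{-d})
\end{equation}
as $\hbar\to0$. For $d\geq3$ it holds whenever $V\in L^1_{loc}(\R^d)$ and $V_-\in L^{\gamma+d/2}(\R^d)$, see Frank \cite{Frank}. For smooth potentials and a non-critical energy, Helffer and Robert \cite{HR1,HR2} improved the error to $\mathcal{O}(\hbar^{1+\gamma-d})$, $\gamma\in[0,1]$. The harmonic oscillator shows that this order is optimal.

Mikkelsen \cite{Mik} obtained the same error for potentials with few derivatives and without a non-critical condition. The purpose of this paper is to prove his theorem, in a stronger form, by little more than integration by parts.

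\subsection{Sharp asymptotics}

As usual, $W^{k,\infty}$ is the space of functions whose weak derivatives of order at most $k$ are bounded. Locally, $W^{1,\infty}$ means Lipschitz and $W^{2,\infty}$ means $C^{1,1}$.

\begin{assumption}\label{AS:main}
The function $V\in L^1_{loc}(\R^d)$ is real and $k\in\{1,2\}$. There are a bounded open set $\Omega$, a compact set $K\subset\Omega$ and a number $\nu>0$ such that $V\in W^{k,\infty}(\Omega)$ and $V\geq\nu$ outside $K$.
\end{assumption}

\begin{thm}\label{THM:main}
Suppose that either $\gamma=0$, $d\geq3$ and $k=1$, or $\gamma\in(0,1]$, $d\geq4$ and $k=2$. If $V$ satisfies Assumption~\ref{AS:main}, then
\begin{equation}\label{EQ:main}
	\Big|\Tr\big[g_\gamma(H)\big]-\frac{1}{(2\pi\hbar)^d}\int_{\R^{2d}}g_\gamma(p^2+V(x))\,dxdp\Big|\leq C\hbar^{1+\gamma-d}
\end{equation}
for all sufficiently small $\hbar$, with $C$ independent of $\hbar$.
\end{thm}

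The main theorem of \cite{Mik} (Theorem~1.5 there) is \eqref{EQ:main} for the same $\gamma$ and $d$. It assumes that $\{V<4\nu\}$ is open and bounded and that $V$ is of class $C^{k,\mu}$ on this set, with $\mu\geq\frac12$ if $\gamma=0$ and $\mu\geq\max(\frac32\gamma-\frac12,0)$ if $\gamma>0$. It is understood there that the closure $K$ of $\{V<3\nu\}$ lies in $\{V<4\nu\}$. This is automatic for continuous $V$, it is used to choose the cut-off in \cite[Lemma~2.4]{Mik}, and without it the statement is false (Remark~\ref{RE:jump}). Any open $\Omega$ with $K\subset\Omega\Subset\{V<4\nu\}$ then fulfils Assumption~\ref{AS:main}. So Theorem~\ref{THM:main} contains Mikkelsen's theorem and removes the conditions on $\mu$. It also covers the counting function for Lipschitz potentials, for which the error in \cite{Mik} is $\mathcal{O}(\hbar^{2/3-d})$ and the sharp error is conjectured.

Other sharp Weyl laws for non-smooth coefficients are due to Bronstein and Ivrii \cite{BI}, Ivrii \cite{Ivrii} and Zielinski \cite{Zielinski}. Like \cite{Mik}, these works rest on microlocal analysis. The proof in \cite{Mik}, which is the only earlier proof of that theorem known to us, frames $H$ between two operators with smoothed potentials. It then combines a rough pseudo-differential calculus and an approximation of the propagator, taken from \cite{Mik2,Mik3}, with a Tauberian theorem, comparison results for operators that agree locally, Agmon estimates and a multiscale argument. Of these steps we keep only the last.

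\subsection{Method of proof}

Let $\rho_k(x,E)$ be the diagonal of the kernel of $g_k(H-E)$. Its classical counterpart is a multiple of $(E-V(x))^{k+d/2}$ for $E>V(x)$, and therefore solves
\begin{equation}\label{EQ:ode}
	(E-V)\,\partial_E\rho-(k+\tfrac d2)\rho=0 .
\end{equation}
For $k=1,2$ an exact identity expresses the failure of $\rho_k$ to solve \eqref{EQ:ode} through matrix elements between eigenfunctions on opposite sides of $E$. These are controlled by an upper bound on the number of states in energy windows of length $\hbar$, and that bound follows from one integration by parts. Integrating \eqref{EQ:ode} from $E=\infty$ to $E=0$ gives $\rho_k$, and the equation itself then gives $\partial_E\rho_k=k\rho_{k-1}$.

The ingredients have the following sources. The identity is a localised form of the trace identity of Harrell and Stubbe \cite{HS1}. Turning such identities into differential inequalities for Riesz means, and integrating up to the Weyl limit, is an idea of Harrell and Hermi \cite{HH}, Stubbe \cite{Stubbe} and Harrell and Stubbe \cite{HS2}. In those works the remainder has a sign and is dropped. Our contribution is to insert a weight, which makes the equation close in the presence of a potential, and to estimate the remainder.

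The summation over energy windows in Lemma~\ref{LE:HS} follows the commutator estimates of Fournais and Mikkelsen \cite{FM} and C\'ardenas and Lafleche \cite{CL}, who take the sharp Weyl law as an input. We obtain the window bound instead from Morawetz's multiplier \cite{Morawetz,PV}, together with the device of adding a variable to a sum of eigenfunctions \cite{JL}. Bounds of this type for Lipschitz metrics were proved by Smith \cite{Smith}. The multiscale argument is that of \cite{IS,Sobolev,Mik}, with a continuous partition of unity in the spirit of \cite{SS}. The passage to $0<\gamma<1$ is M.~Riesz's classical convexity argument.

\subsection{Organisation of the paper}

Section~\ref{SEC:pre} contains notation and two elliptic estimates. In Section~\ref{SEC:model} we prove the sum rule and deduce a sharp Weyl law on a ball. In Section~\ref{SEC:proof} we rescale this result and prove Theorem~\ref{THM:main}. Only textbook facts are used without proof: basic spectral theory, interior elliptic regularity, the mean value inequality for subharmonic functions and, to identify one constant, the Feynman--Kac formula.

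\section{Preliminaries}\label{SEC:pre}

Throughout, $d\geq3$, $\hbar\in(0,1]$ and all functions are real. We write $B_r=B(0,r)$. The norms of $L^2(\R^d)$, $L^2(U)$ and $W^{k,\infty}(\R^d)$ are denoted by $\norm{\cdot}$, $\norm{\cdot}_U$ and $\norm{\cdot}_{k,\infty}$.

All our potentials are locally integrable and bounded below, and $H$ is the operator of the closed form $\int(\hbar^2|\nabla u|^2+Vu^2)$ on $\{u\in H^1(\R^d):\int|V|u^2<\infty\}$. Let $V$ be bounded on an open set $U$. Then functions in $\mathcal{D}(H)$ belong to $H^2_{loc}(U)$. Conversely, every $u\in H^1(\R^d)$ with compact support in $U$ and $\Delta u\in L^2(\R^d)$ belongs to $\mathcal{D}(H)$. Where $V$ is Lipschitz, eigenfunctions are $C^2$.

We call $V$ \emph{confining} if in addition $V(x)\to\infty$ as $|x|\to\infty$. Then $H$ has an orthonormal basis of eigenfunctions $\psi_j$ with eigenvalues $E_j\to\infty$, and we set
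\begin{equation*}
	\rho_\gamma(x,E)=\sum_jg_\gamma(E_j-E)\psi_j(x)^2,\qquad\rho_\gamma(x)=\rho_\gamma(x,0).
\end{equation*}
The trace in \eqref{EQ:main} is $\int\rho_\gamma$, and the phase-space term is $\int\rho^\cl_\gamma$, where
\begin{equation*}
	\rho_\gamma^\cl=L_\gamma\hbar^{-d}V_-^{\gamma+d/2},\qquad L_\gamma=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)} .
\end{equation*}

Fix an even function $0\leq\eta\in C_0^\infty(B_{1/2})$ with $\int\eta=1$, and let $b_\hbar=b*\hbar^{-d}\eta(\cdot/\hbar)$. For $k\in\{1,2\}$ we have the usual bounds
\begin{equation}\label{EQ:moll}
	|b-b_\hbar|+\hbar^2|\nabla^2b_\hbar|\leq C\hbar^k\norm{b}_{k,\infty},\qquad\norm{b_\hbar}_{1,\infty}\leq\norm{b}_{1,\infty}.
\end{equation}

\begin{lemma}\label{LE:elliptic}
Let $0<r<r'$ and $\lambda\geq0$. If $u\in H^1(B_{r'})$ and $f=(-\hbar^2\Delta+\lambda)u\in L^2(B_{r'})$, then
\begin{equation*}
	\lambda\norm{u}_{B_r}+\sum_{|\alpha|\leq2}\norm{(\hbar\partial)^\alpha u}_{B_r}\leq C\big(\norm{u}_{B_{r'}}+\norm{f}_{B_{r'}}\big),
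\end{equation*}
where $C$ depends only on $d$, $r$ and $r'$.
\end{lemma}

\begin{proof}
For $\theta\in C_0^\infty(B_{r'})$ we have $\norm{\hbar\nabla(\theta u)}^2+\lambda\norm{\theta u}^2=\langle\theta^2u,f\rangle+\hbar^2\norm{u\nabla\theta}^2$. This bounds $\hbar\nabla u$ in $L^2$ on every smaller ball. Now take $\theta=1$ on $B_r$ and apply Plancherel's theorem to $(-\hbar^2\Delta+\lambda)(\theta u)=\theta f-2\hbar^2\nabla\theta\cdot\nabla u-\hbar^2u\Delta\theta$.
\end{proof}

\begin{lemma}\label{LE:mean}
Let $V$ be confining. Suppose that on $B(x,r)$ it is Lipschitz and $V\geq-M\hbar^2r^{-2}$, where $M>0$. Let $J\subset\{j:E_j\leq0\}$, and let $X_J$ be the closed unit ball of the span of $\{\psi_j\}_{j\in J}$. Then
\begin{equation*}
	\sum_{j\in J}\psi_j(x)^2\leq Cr^{-d}\sup_{u\in X_J}\norm{u}_{B(x,r)}^2,
\end{equation*}
where $C$ depends only on $d$ and $M$. In particular $\rho_0(x)\leq Cr^{-d}$.
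\end{lemma}

\begin{proof}
Let $\sum_{j\in J}c_j^2=1$ and put
\begin{equation*}
	w(y,t)=\sum_{j\in J}c_j\cos\big(|E_j|^{1/2}t/\hbar\big)\psi_j(y).
\end{equation*}
Then $w(\cdot,t)\in X_J$ for all $t$, and $\hbar^2\Delta_{y,t}w=Vw$. Hence $\Delta_{y,t}(w^2)\geq-2Mr^{-2}w^2$ for $y\in B(x,r)$, so that $w(y,t)^2e^{\sqrt{2M}\tau/r}$ is subharmonic in $(y,t,\tau)\in B(x,r)\times\R^2$. The mean value inequality on the ball of radius $r$ around $(x,0,0)$ gives $w(x,0)^2\leq Cr^{-d}\sup_t\norm{w(\cdot,t)}^2_{B(x,r)}$. It remains to maximise $w(x,0)^2$ over $(c_j)$.
\end{proof}

\section{Auxiliary results and the model problem}\label{SEC:model}

The following assumption is in force throughout this section.

\begin{assumption}\label{AS:model}
The potential $V$ is confining, $k\in\{1,2\}$ and $\norm{V}_{W^{k,\infty}(B_8)}\leq M$.
\end{assumption}

Constants in this section depend only on $d$ and $M$. In particular they do not depend on the values of $V$ outside $B_8$. Put $m_j=\norm{\psi_j}_{B_5}$. If $E_j\leq0$, we apply Lemma~\ref{LE:elliptic} with $\lambda=|E_j|$, first to $\psi_j$ with $f=-V\psi_j$ and then to $\hbar\partial_l\psi_j$ with $f=-\hbar\partial_l(V\psi_j)$. This gives
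\begin{equation}\label{EQ:eigen}
	|E_j|\,\norm{\psi_j}_{B_4}+\sum_{|\alpha|\leq3}\norm{(\hbar\partial)^\alpha\psi_j}_{B_4}\leq Cm_j .
\end{equation}
We first count the states in energy windows of length $\hbar$.

\begin{lemma}\label{LE:window}
For $n=0,1,2,\dots$ let $J_n=\{j:-(n+1)\hbar<E_j\leq-n\hbar\}$. Then
\begin{equation*}
	\sum_{E_j\leq0}m_j^2\leq C\hbar^{-d}\qquad\text{and}\qquad\sum_{j\in J_n}m_j^2\leq C\hbar^{1-d}.
\end{equation*}
\end{lemma}

\begin{proof}
We use Lemma~\ref{LE:mean} with $r=\hbar$ at every $x\in B_5$. The first bound follows at once. For the second we must show that $\norm{u}^2_{B(x,\hbar)}\leq C\hbar$ for $u\in X_{J_n}$.

Let $E=-n\hbar$, so that $\norm{(H-E)u}\leq\hbar$. Lemma~\ref{LE:elliptic} gives $\norm{\hbar\nabla u}_{B_7}\leq C$. Fix $\theta\in C_0^\infty(B_7)$ with $\theta=1$ on $B_6$. Then $v=\theta u$ satisfies
\begin{equation}\label{EQ:quasi}
	\norm{v}+\norm{\hbar\nabla v}\leq C,\qquad\norm{(H-E)v}\leq C\hbar .
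\end{equation}
The function $a(y)=(|y-x|^2+\hbar^2)^{1/2}$ is convex, with $|\nabla a|\leq1$ and $0\leq\Delta a\leq d/\hbar$. Since $d\geq3$,
\begin{equation*}
	-\Delta^2a=\frac{(d-1)(d-3)}{a^3}+\frac{6(d-3)\hbar^2}{a^5}+\frac{15\hbar^4}{a^7}\geq\hbar^{-3}\boldsymbol{1}_{B(x,\hbar)} .
\end{equation*}
Integration by parts gives Morawetz's identity
\begin{equation*}
\begin{aligned}
	&2\hbar^2\int\nabla v\cdot(\nabla^2a)\nabla v-\frac{\hbar^2}{2}\int(\Delta^2a)v^2\\
	&\qquad=\big\langle(H-E)v,\,2\nabla a\cdot\nabla v+(\Delta a)v\big\rangle+\int(\nabla a\cdot\nabla V)v^2 .
\end{aligned}
\end{equation*}
The left side is at least $(2\hbar)^{-1}\norm{u}^2_{B(x,\hbar)}$. The right side is at most $C$ by \eqref{EQ:quasi}.
\end{proof}

Let $Q=\boldsymbol{1}_{(0,\infty)}(H)$. The next lemma says that a differential operator moves only a fraction $\mathcal{O}(\hbar)$ of the states across the energy $0$.

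\begin{lemma}\label{LE:HS}
Let $D=\sum_{|\alpha|\leq k}b^\alpha(\hbar\partial)^\alpha$ have Lipschitz coefficients $b^\alpha$ supported in $B_3$. Then
\begin{equation*}
	\sum_{E_j\leq0}\norm{QD\psi_j}^2\leq C\hbar^{1-d}\max_\alpha\norm{b^\alpha}_{1,\infty}^2 .
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $D=b(\hbar\partial)^\alpha$ and $\norm{b}_{1,\infty}=1$. For $E_j\leq0$ let $v_j=b_\hbar(\hbar\partial)^\alpha\psi_j$. The eigenvalue equation gives
\begin{equation*}
	(H-E_j)v_j=-\hbar^2(2\nabla b_\hbar\cdot\nabla+\Delta b_\hbar)(\hbar\partial)^\alpha\psi_j+b_\hbar[V,(\hbar\partial)^\alpha]\psi_j .
\end{equation*}
By \eqref{EQ:moll}, \eqref{EQ:eigen} and $|\alpha|\leq k$, we therefore have $v_j\in\mathcal{D}(H)$ and
\begin{equation*}
	\norm{D\psi_j-v_j}+\hbar\norm{v_j}+\norm{(H-E_j)v_j}\leq C\hbar m_j .
\end{equation*}
If $j\in J_n$, then $H-E_j+\hbar\geq(n+1)\hbar$ on the range of $Q$, and hence $\norm{Qv_j}\leq Cm_j/(n+1)$. By Lemma~\ref{LE:window},
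\begin{equation*}
	\sum_{E_j\leq0}\norm{QD\psi_j}^2\leq C\hbar^{2-d}+C\sum_{n\geq0}\frac{\hbar^{1-d}}{(n+1)^2}\leq C\hbar^{1-d}.\qedhere
\end{equation*}
\end{proof}

We come to the main step. Put $s=k+d/2$ and
\begin{equation*}
	q(x,E)=k(E-V(x))\rho_{k-1}(x,E)-s\rho_k(x,E).
\end{equation*}
This is the left side of \eqref{EQ:ode} for $\rho=\rho_k$.

\begin{proposition}\label{PRO:sumrule}
For every $\varphi\in W^{k,\infty}(\R^d)$ supported in $B_1$ and every $E\geq0$,
\begin{equation*}
	\Big|\int\varphi(x)q(x,E)\,dx\Big|\leq C\hbar^{k-d}(1+E)^{(k+d)/2}\norm{\varphi}_{k,\infty}.
\end{equation*}
\end{proposition}

\begin{proof}
The operator $(H-E)/(1+E)$ has semiclassical parameter $\hbar(1+E)^{-1/2}$, and its potential satisfies Assumption~\ref{AS:model} with $M+1$. Its function $q$ at energy $0$ is $(1+E)^{-k}q(\cdot,E)$. So it suffices to treat $E=0$, where (with $0^0=1$)
\begin{equation*}
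	q=\sum_{E_j\leq0}\Big(k|E_j|^{k-1}(E_j-V)-\frac d2|E_j|^k\Big)\psi_j^2 .
\end{equation*}
Let $\norm{\varphi}_{k,\infty}=1$ and $\zeta=\varphi_\hbar\in C_0^\infty(B_2)$. By \eqref{EQ:eigen} and Lemma~\ref{LE:window} we have $\int_{B_2}(\rho_{k-1}+\rho_k)\leq C\hbar^{-d}$. Hence \eqref{EQ:moll} gives
\begin{equation}\label{EQ:small}
	\Big|\int(\varphi-\zeta)q\Big|+\hbar^2\Big|\int(\Delta\zeta)\rho_{k-1}\Big|\leq C\hbar^{k-d}.
\end{equation}

\emph{The sum rule.} For $l=1,\dots,d$ fix $G_l\in C_0^\infty(B_3)$ with $G_l(x)=x_l$ on $B_2$, and let $T_l=\hbar(2\zeta\partial_l+(\partial_l\zeta))$. We have $\psi_jT_l\psi_j=\hbar\partial_l(\zeta\psi_j^2)$, and $(H-E_j)G_l\psi_j=-2\hbar^2\partial_l\psi_j$ on $B_2$. Integrating by parts, we find
\begin{align}
	\sum_l\langle T_l\psi_j,G_l\psi_j\rangle&=-d\hbar\int\zeta\psi_j^2,\label{EQ:rule1}\\
	\sum_l\langle T_l\psi_j,(H-E_j)G_l\psi_j\rangle&=-\hbar^3\int\big(4\zeta|\nabla\psi_j|^2-(\Delta\zeta)\psi_j^2\big)\notag\\
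	&=-\hbar\int\big(4\zeta(E_j-V)+\hbar^2\Delta\zeta\big)\psi_j^2 .\label{EQ:rule2}
\end{align}
In the last step we tested the eigenvalue equation against $\zeta\psi_j$. Multiply \eqref{EQ:rule1} by $2|E_j|^k$ and \eqref{EQ:rule2} by $-k|E_j|^{k-1}$, add, and sum over $E_j\leq0$. Expanding the inner products in the basis $(\psi_i)$ yields
\begin{equation}\label{EQ:sumrule}
	4\hbar\int\zeta q+k\hbar^3\int(\Delta\zeta)\rho_{k-1}=\sum_l\sum_{E_j\leq0}\sum_ic_{ij}\langle\psi_i,T_l\psi_j\rangle\langle\psi_i,G_l\psi_j\rangle,
\end{equation}
where
\begin{equation*}
	c_{ij}=2|E_j|^k-k|E_j|^{k-1}(E_i-E_j)=
	\begin{cases}
		-(E_i+E_j)&\text{if }k=1,\\
		2E_iE_j&\text{if }k=2.
	\end{cases}
\end{equation*}
Both $c_{ij}$ and $\langle\psi_i,G_l\psi_j\rangle$ are symmetric in $i$ and $j$, while $\langle\psi_i,T_l\psi_j\rangle$ is antisymmetric. So the finitely many terms with $E_i\leq0$ cancel. In the other terms $E_j\leq0<E_i$, and thus $|c_{ij}|\leq(E_i-E_j)^k$.

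\emph{The remainder.} Let $A_l=\hbar(2\nabla G_l\cdot\nabla+(\Delta G_l))$. Commuting $H$ with $G_l$ once or twice, we get $(H-E_j)^kG_l\psi_j=\hbar^kD_l\psi_j$, where
\begin{equation*}
	D_l=-A_l\quad\text{if }k=1,\qquad D_l=\hbar[\Delta,A_l]+2\nabla G_l\cdot\nabla V\quad\text{if }k=2 .
\end{equation*}
Here $G_l\psi_j$ and $A_l\psi_j$ lie in $\mathcal{D}(H)$ by \eqref{EQ:eigen}. The operators $T_l$ and $D_l$ have the form required in Lemma~\ref{LE:HS}. Their coefficients are bounded by $C$ in $W^{1,\infty}$, by \eqref{EQ:moll} and Assumption~\ref{AS:model} respectively. By the Cauchy--Schwarz inequality, the right side of \eqref{EQ:sumrule} is therefore at most
\begin{equation*}
	\hbar^k\sum_l\sum_{E_j\leq0}\norm{QT_l\psi_j}\,\norm{QD_l\psi_j}\leq C\hbar^{k+1-d}
\end{equation*}
in absolute value. Divide by $4\hbar$ and use \eqref{EQ:small}.
\end{proof}

Integrating the differential equation now solves the model problem.

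\begin{thm}\label{THM:model}
Suppose that Assumption~\ref{AS:model} holds and that $V\leq-\frac12$ on $B_8$. Let $\gamma=k-1$. For every non-negative $\varphi\in W^{k,\infty}(\R^d)$ supported in $B_1$,
\begin{equation*}
	\Big|\int\varphi\,(\rho_\gamma-\rho_\gamma^\cl)\Big|\leq C\hbar^{1+\gamma-d}\norm{\varphi}_{k,\infty}.
\end{equation*}
\end{thm}

\begin{proof}
Let $\norm{\varphi}_{k,\infty}=1$, $W=V_-$ and $\omega=\varphi W^{s-1}$. For $E\geq0$ put
\begin{equation*}
	F(E)=\int\frac{\omega(x)\rho_k(x,E)}{(E+W(x))^s}\,dx .
\end{equation*}
This function is locally Lipschitz, and $F'(E)=\int\omega(E+W)^{-s-1}q(\cdot,E)$ almost everywhere. Since $\norm{\omega(E+W)^{-s-1}}_{k,\infty}\leq C(1+E)^{-s-1}$, Proposition~\ref{PRO:sumrule} gives
\begin{equation*}
	|F'(E)|\leq C\hbar^{k-d}(1+E)^{-1-k/2}.
\end{equation*}
So the limit $F(\infty)$ exists, and $|F(0)-F(\infty)|\leq C\hbar^{k-d}$. The same proposition, for $E=0$ and the test function $\varphi/W$, gives $|k\int\varphi\rho_\gamma-sF(0)|\leq C\hbar^{k-d}$. Therefore
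\begin{equation}\label{EQ:limit}
	\Big|\int\varphi\rho_\gamma-\frac skF(\infty)\Big|\leq C\hbar^{k-d}.
\end{equation}

It remains to compute $F(\infty)$. Here $\hbar$ and $V$ are fixed, and no rate of convergence is needed. The function $I(E)=\int\omega\rho_k(\cdot,E)$ vanishes for $E<\inf V$, and $E^{-s}I(E)\to F(\infty)$ as $E\to\infty$. By dominated convergence,
\begin{equation*}
	\Gamma(s+1)F(\infty)=\lim_{t\downarrow0}t^{s+1}\int_\R e^{-tE}I(E)\,dE=k!\,\lim_{t\downarrow0}t^{d/2}\int\omega(x)e^{-tH}(x,x)\,dx .
\end{equation*}
The Feynman--Kac formula \cite[Section~6]{Simon} states that
\begin{equation*}
	e^{-tH}(x,x)=(4\pi\hbar^2t)^{-d/2}\,\mathbb{E}\exp\Big(-t\int_0^1V\big(x+\hbar\sqrt{2t}\,\beta_\tau\big)\,d\tau\Big),
\end{equation*}
where $\beta$ is the standard Brownian bridge. As $V$ is bounded below, and bounded on $B_8$, the expectation stays bounded and tends to $1$ for $x\in B_1$. Thus $F(\infty)=L_k\hbar^{-d}\int\omega$. Since $sL_k=kL_{k-1}$, this means that $\frac skF(\infty)=\int\varphi\rho_\gamma^\cl$, and \eqref{EQ:limit} is the claim.
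\end{proof}

\section{From the model problem to the main theorem}\label{SEC:proof}

\subsection{Localisation of the trace}

In this subsection $V$ is confining and satisfies Assumption~\ref{AS:main} with $\norm{V}_{W^{k,\infty}(\Omega)}\leq M$. We let $\gamma=k-1$ and assume that $d\geq3+\gamma$. The constants, and the smallness required of $\hbar$, depend only on $d$, $M$, $\nu$, $K$ and $\Omega$.

The function $W=V_-$ is Lipschitz on $\R^d$ and supported in $K$. Choose $\kappa=\kappa(d,M)>0$ such that $\ell=\kappa W$ has Lipschitz constant at most $\frac1{16}$. Put
\begin{equation*}
	\delta=(\hbar/\kappa)^{2/3},\qquad\chi=\chi_0(W/\delta),
\end{equation*}
where $\chi_0\colon\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,2]$ and equal to $0$ on $[3,\infty)$. We take $\hbar$ so small that $3\delta<\nu$ and $\delta<\dist(K,\Omega^c)$. The first lemma deals with the turning points and the forbidden region together.

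\begin{lemma}\label{LE:outer}
We have $\int\chi^2(\rho_\gamma+\rho^\cl_\gamma)\leq C\hbar^{1+\gamma-d}$.
\end{lemma}

\begin{proof}
Testing the eigenvalue equation against $\chi^2\psi_j$ gives
\begin{equation*}
	\int(V-E_j)\chi^2\psi_j^2=\hbar^2\int|\nabla\chi|^2\psi_j^2-\hbar^2\int|\nabla(\chi\psi_j)|^2 .
\end{equation*}
Drop the last term and sum over $E_j\leq0$. Since $\hbar^2|\nabla\chi|^2\leq C\hbar^2\delta^{-2}\leq C\delta$, we get
\begin{equation*}
	\int\chi^2(\rho_1+\delta\rho_0)\leq\int\big(\hbar^2|\nabla\chi|^2+(\delta-V)\chi^2\big)\rho_0\leq C\delta\int_{\{|V|\leq3\delta\}}\rho_0 .
\end{equation*}
If $|V(x)|\leq3\delta$, then $x\in K$, and on $B(x,\delta)\subset\Omega$ we have $V\geq-C\delta=-C\kappa^{-2}\hbar^2\delta^{-2}$. So $\rho_0(x)\leq C\delta^{-d}$ by Lemma~\ref{LE:mean}, and therefore $\int\chi^2\rho_\gamma\leq C\delta^{\gamma-d}$. Also $\int\chi^2\rho_\gamma^\cl\leq C\hbar^{-d}\delta^{\gamma+d/2}\leq C\delta^{\gamma-d}$. Finally, $\frac23(\gamma-d)\geq1+\gamma-d$ because $d\geq3+\gamma$.
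\end{proof}

\begin{lemma}\label{LE:inner}
We have $\big|\int(1-\chi^2)(\rho_\gamma-\rho^\cl_\gamma)\big|\leq C\hbar^{1+\gamma-d}$.
\end{lemma}

\begin{proof}
For $x\in\R^d$ define
\begin{equation*}
	\varphi_x(y)=\big(1-\chi(y)^2\big)\,\ell(y)^{-d}\,\eta\Big(\frac{y-x}{\ell(y)}\Big),
\end{equation*}
understood as $0$ where $W(y)\leq2\delta$. Then $\int\varphi_x(y)\,dx=1-\chi(y)^2$. If $\varphi_x(y)\neq0$, then $|y-x|\leq\ell(y)/2$, and so $\ell(x)\geq\frac{31}{32}\ell(y)$. Hence $\varphi_x$ vanishes unless $W(x)\geq\delta$, and it is supported in $B(x,\ell(x))$.

Fix $x$ with $W(x)\geq\delta$. The substitution $y=x+\ell(x)z$ turns $H/W(x)$ into $-\tilde\hbar^2\Delta+\tilde V$, where
\begin{equation*}
	\tilde\hbar=\Big(\frac{\delta}{W(x)}\Big)^{3/2}\leq1,\qquad\tilde V(z)=\frac{V(x+\ell(x)z)}{W(x)} .
\end{equation*}
On $B(x,8\ell(x))$ we have $|W-W(x)|\leq W(x)/2$. So this ball lies in $K$, and on $B_8$ we have $-\frac32\leq\tilde V\leq-\frac12$ and $|\partial^\alpha\tilde V|\leq M\ell(x)^{|\alpha|}/W(x)\leq C$ for $1\leq|\alpha|\leq k$. The function $\tilde\varphi(z)=\ell(x)^d\varphi_x(x+\ell(x)z)$ is supported in $B_1$, where it equals
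\begin{equation*}
	\Big(1-\chi_0\big(\delta^{-1}W(x)|\tilde V(z)|\big)^2\Big)\,|\tilde V(z)|^{-d}\,\eta\big(z/|\tilde V(z)|\big).
\end{equation*}
The first factor is identically $1$ unless $\delta^{-1}W(x)\leq6$, so $\norm{\tilde\varphi}_{k,\infty}\leq C$. The quantum and classical densities of the rescaled operator at $z$ are $\ell(x)^dW(x)^{-\gamma}$ times those of $H$ at $y$. Theorem~\ref{THM:model} thus gives
\begin{equation*}
	\Big|\int\varphi_x(\rho_\gamma-\rho_\gamma^\cl)\,dy\Big|\leq C\ell(x)^{-d}W(x)^\gamma\,\tilde\hbar^{1+\gamma-d}\leq C\hbar^{1+\gamma-d}\,W(x)^{(d-3-\gamma)/2}.
\end{equation*}
The last exponent is non-negative, and we integrate over $x\in K$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
By Assumption~\ref{AS:main}, $V$ is bounded below and the spectrum of $H$ below $\nu$ is discrete. For $E<\nu$ put
\begin{equation*}
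	R_\gamma(E)=\Tr\big[g_\gamma(H-E)\big]-\frac{1}{(2\pi\hbar)^d}\int_{\R^{2d}}g_\gamma(p^2+V(x)-E)\,dxdp .
\end{equation*}
This function is right continuous and vanishes for $E<\inf V$.

First let $\gamma\in\{0,1\}$. The potentials $V_n=V+n^{-1}\dist(\cdot,\Omega)$ are confining. Lemmas~\ref{LE:outer} and~\ref{LE:inner} prove \eqref{EQ:main} for $V_n-E$, uniformly in $n\geq1$ and $\inf V\leq E\leq\nu/2$. The phase-space integral does not depend on $n$. As $n\to\infty$, the min-max values of $-\hbar^2\Delta+V_n$ decrease to those of $H$, because compactly supported functions are dense in the form domain of $H$. So the traces converge whenever $E$ is not an eigenvalue of $H$. By right continuity,
\begin{equation}\label{EQ:endpoints}
	\sup_{E\leq0}|R_\gamma(E)|\leq C\hbar^{1+\gamma-d},
\end{equation}
which proves the theorem for $\gamma=0$ and $\gamma=1$.

Now let $0<\gamma<1$. Since $d\geq4$ and $k=2$, the bound \eqref{EQ:endpoints} holds for both $R_0$ and $R_1$. For $\sigma>0$ we have $g_\sigma(t)=\sigma\int_0^\infty\tau^{\sigma-1}g_0(t+\tau)\,d\tau$, and hence
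\begin{equation*}
	R_\sigma(E)=\sigma\int_0^\infty\tau^{\sigma-1}R_0(E-\tau)\,d\tau .
\end{equation*}
In particular $R_1$ is a primitive of $R_0$. We take $\sigma=\gamma$ and integrate by parts on $[\hbar,\infty)$:
\begin{equation*}
	\frac{R_\gamma(0)}{\gamma}=\int_0^\hbar\tau^{\gamma-1}R_0(-\tau)\,d\tau+\hbar^{\gamma-1}R_1(-\hbar)-(1-\gamma)\int_\hbar^\infty\tau^{\gamma-2}R_1(-\tau)\,d\tau .
\end{equation*}
By \eqref{EQ:endpoints}, each of the three terms is $\mathcal{O}(\hbar^{1+\gamma-d})$.
\end{proof}

\begin{remark}\label{RE:jump}
This remark is not used above. It justifies our reading of the hypothesis of \cite{Mik}, by showing that \eqref{EQ:main} can fail, for any given $\gamma\in[0,1]$, if $V$ may jump at the boundary of $\{V<4\nu\}$.

Take disjoint cubes $S_1,S_2,\dots$ in a bounded set, and divide $S_n$ into cubic cells of side $r_n$, where $r_n\downarrow0$. In each cell take the concentric open subcube with a quarter of the volume, and let $U_n$ be the union of these subcubes in $S_n$. Put $V=-1$ on $\bigcup_nU_n$ and $V=1$ elsewhere. Then $\{V<1\}$ is open and bounded, and $V$ is constant on it.

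The mean of $V$ over a cell is $\frac12$. By Poincar\'e's inequality, $\int(\hbar^2|\nabla u|^2+Vu^2)\geq\frac14\int u^2$ on each cell of side at most $c_d\hbar$. For $\hbar=r_n/c_d$, Neumann bracketing therefore bounds $\Tr[g_\gamma(H)]$ by the sum of the Neumann traces of $g_\gamma(-\hbar^2\Delta-1)$ on the finitely many subcubes that form $U_1,\dots,U_{n-1}$. The volume $|U_n|=|S_n|/4$ does not depend on $r_n$. By Weyl's law for a cube, we can choose $r_n$ inductively so small that this sum is at most $L_\gamma\hbar^{-d}(\sum_{m<n}|U_m|+\frac12|U_n|)$ and that $\hbar\leq|U_n|^2$. The phase-space term is $L_\gamma\hbar^{-d}\sum_m|U_m|$. So along this sequence of $\hbar$ the left side of \eqref{EQ:main} is at least $\frac12L_\gamma\hbar^{1/2-d}$.
\end{remark}

\end{document}
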